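\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{fac}[dfn]{Fact}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\def\cM{{\mathcal M}}
\def\bM{\overline{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Si{\Sigma}
\def\db{\overline{\partial}}
\def\e{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ind}{Ind}

\title{Surgery on constrained moduli spaces of holomorphic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a surgery theorem for moduli spaces of pseudoholomorphic spheres with incidence constraints. In a stable range of dimensions, every manifold normally bordant to a compact, transversely cut out moduli space is the entire moduli space for another tame almost complex structure. As a corollary, on simply connected semipositive manifolds of dimension at least $14$, genus zero Gromov-Witten invariants with positive Chern number and constraints of codimension at least $4$ are sharp: for some tame structure the number of spheres is the absolute value of the invariant. For classes of least area, we determine exactly which manifolds occur as moduli spaces in the stable range.
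\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov-Witten invariants are meant to count pseudoholomorphic curves that meet given submanifolds. Filippenko \cite{Fil} showed how to impose such constraints within the polyfold theory of Hofer-Wysocki-Zehnder \cite{HWZ}, so that an abstract perturbation turns the constrained moduli space into a smooth compact object. Its points satisfy the constraints, but in general they no longer solve the Cauchy-Riemann equation. Only the bordism class of this object is independent of choices, as was already the case in Gromov's construction \cite{Gr85}.

This leaves the converse question: is the bordism class all that the symplectic form imposes on the actual curves? For example, if an invariant vanishes, is there a tame almost complex structure with no curves through the constraints? In dimension four there is more rigidity than bordism accounts for, since two points of $\C P^2$ lie on exactly one $J$-line for every tame $J$ \cite{Gr85}. We show that in high dimensions there is no further rigidity. Surgeries on a moduli space of spheres, including the cancellation of two curves of opposite sign, can be carried out by changing $J$ alone.

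Section~\ref{subsec:results} contains the theorem and a plan of its proof. Applications are derived in Section~\ref{subsec:applications}.

\subsection{Results and outline}\label{subsec:results}

Our model is the following classical statement from normal bordism theory; compare \cite{HQ,Ko}.

\begin{fac}\label{fac:classical} {\bf (Surgery on zero sets)}
Let $s$ be a transverse section of a vector bundle $E$ over a closed manifold $B$, with zero set of dimension $d$, where $\dim B\geq 2d+3$. Let $X$ be a closed $d$-manifold with a map $f:X\to B$ and a stable isomorphism $TX\cong f^*(TB-E)$. If $X$ is bordant to $s^{-1}(0)$ with these structures, then $X$ is the zero set of a transverse section of $E$.
\end{fac}

We now set up the analog for spheres. Fix a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$, a class $A\in H_2(M;\mathbb Z)$ with $\omega(A)>0$, and closed submanifolds $N_1,\dots,N_m\subset M$ all of whose multiple intersections are transverse. We allow $m=0$, and write $N=\bigcup N_i$. For a tame almost complex structure $J$, let $\bM(J)$ be the space of genus zero stable $J$-holomorphic maps in class $A$ whose $i$-th marked point maps to $N_i$. Its expected dimension is
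$$d=2n-6+2c_1(A)+2m-\sum_i\codim N_i .$$
We call $J$ {\bf regular} if every element of $\bM(J)$ is a simple map of a smooth sphere and is cut out transversely. Then $\bM(J)$ is a closed $d$-manifold, which we denote by $\cM(J)$. Regularity is an open condition.

A {\bf family} over a manifold $X$ consists of smooth maps $u_x:S^2\to M$ in class $A$ and distinct points $z_i(x)\in u_x^{-1}(N_i)$, depending smoothly on $x\in X$. If $m\geq3$ we normalize $(z_1,z_2,z_3)=(0,1,\infty)$. A family determines the virtual bundle
$$\Ind=\operatorname{ind}\big(\db \text{ on } u_x^*TM\big)+\bigoplus_i T_{z_i}S^2-\bigoplus_i (TM/TN_i)_{u_x(z_i)}-\mathfrak{sl}_2(\C)$$
of rank $d$ over $X$. A {\bf normal structure} on $X$ is a family together with a stable isomorphism $TX\cong\Ind$. Bordism of manifolds with normal structure is called {\bf normal bordism}. For regular $J$, the manifold $\cM(J)$ has a natural normal structure. (For $d=0$ and $m<3$ it depends on a choice of parametrizations, but only up to homotopy.)

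By the {\bf stable range} we mean the conditions
\begin{equation}\label{eq:range}
d\geq0,\quad n\geq 4d+7,\quad \codim N_i\geq d+4,\quad\text{and}\quad d=0\ \text{ or }\ m\geq3 .
\end{equation}

\begin{mainthm} {\bf (Surgery on moduli spaces)}
Assume \eqref{eq:range}, and let $J$ be regular. Let $X$ be a closed, possibly empty, $d$-manifold with a normal structure that is normally bordant to $\cM(J)$. Then there are a regular $\omega$-tame $J'$ and a diffeomorphism $\cM(J')\cong X$ under which the normal structures are homotopic.
\end{mainthm}

To prove Fact~\ref{fac:classical}, one embeds the bordism in $B$ and alters $s$ near it. For curves there are two obstacles. A change of $J$ affects every curve through its support, and not only the curves close to the bordism. Moreover, the change cannot be $C^0$-small, because a regular curve survives all $C^0$-small changes.

We represent the bordism by a family of symplectic spheres, which sweeps out a submanifold $Z\subset M$ away from $N$. We make all of these spheres holomorphic by changing $J$ in a very thin neighborhood of $Z$. A new curve might now follow $Z$ for a while and then leave. We exclude this by arranging beforehand that the relevant part of $Z$ is complete pluripolar. Curves that stay close to a member of the family are controlled by pairing the equation with a cokernel element that has a pointwise sign. What is left is a finite dimensional problem as in Fact~\ref{fac:classical}.

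Section~\ref{sec:local} provides the tools for changing $J$. Section~\ref{sec:linear} shows how to enlarge the kernel of the linearized operator in a controlled way. In Section~\ref{sec:model} we build a finite dimensional model along the bordism, and in Section~\ref{sec:surgery} we prove the theorem.

\begin{rmk}
The closest earlier results known to us are Welschinger's sharpness theorems for counts of real rational curves, surveyed in \cite{We}. They concern particular real manifolds and constraints, and use other methods. Refinements of Gromov-Witten invariants with values in generalized homology and complex bordism are constructed in \cite{AMS,AB}. These are obstructions, whereas Theorem~\ref{thm:main} is an existence statement.

Three of our tools are adapted from other settings. Complete pluripolar graphs of lacunary series go back to Diederich-Forn{\ae}ss \cite{DF} and Levenberg-Martin-Poletsky \cite{LMP}. Lemma~\ref{lem:diffeo} is an instance of Gromov's local flexibility; see \cite{BH}. Perturbing normal operators by zeroth order terms to control their kernels follows Wendl \cite{Wen}.
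\end{rmk}

\begin{rmk}
The structure $J'$ is smooth and tame, but we do not claim that it is compatible. The bounds in \eqref{eq:range} are not meant to be optimal. The theorem starts from a regular $J$, so it does not apply to moduli spaces that must contain nodal or multiply covered curves.
\end{rmk}

\subsection{Applications}\label{subsec:applications}

\subsubsection{Gromov-Witten invariants}
Suppose that $M$ is semipositive, $c_1(A)>0$, $d=0$, and the $N_i$ are oriented. Then a generic tame $J$ is regular, by the dimension count for nodal and multiply covered curves in \cite[Ch.~6]{MS}. The signed count of $\cM(J)$ is the Gromov-Witten invariant $GW=GW_A(N_1,\dots,N_m)$ of \cite[Ch.~7]{MS}. See \cite{Sch} for its agreement with the polyfold invariant.

\begin{cor} {\bf (Gromov-Witten invariants are sharp)}
In this setting, assume that $M$ is simply connected of dimension at least $14$, and that the $N_i$ are connected of codimension at least $4$. Then
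$$\{\#\cM(J)\mid J\text{ regular}\}=\{|GW|,\ |GW|+2,\ |GW|+4,\ \dots\}.$$
In particular, $GW\neq0$ if and only if $\bM(J)\neq\emptyset$ for every tame $J$.
\end{cor}

\begin{proof}
The space of marked maps satisfying the constraints fibers over the connected space of choices of marked points and their images. The fibers are connected, since $\pi_1(M)=0$ and $\pi_2(M)=H_2(M;\mathbb Z)$. The bundle $\Ind$ is oriented. So finite sets with normal structure are classified up to normal bordism by their signed count. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsubsection{Classes of least area}
When no bubbling is possible, we obtain a classification.

\begin{cor} {\bf (Normal bordism is a complete invariant)}
Assume \eqref{eq:range}, that the $N_i$ are disjoint, and that $\omega(A)$ is the least positive area of a sphere in $M$. Then the manifolds $\cM(J)$, for regular $J$, are exactly the representatives of one normal bordism class. This class is nonzero if and only if $\bM(J)\neq\emptyset$ for every tame $J$.
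\end{cor}

\begin{proof}
Every stable map has a single nonconstant component, which is simple. A tree of constant components would carry two marked points with the same image, which is impossible. So generic $J$ are regular, and generic paths between them give normal bordisms. Theorem~\ref{thm:main} realizes every representative.
\end{proof}

\subsubsection{Lines in projective space}
Let $k\geq1$ and $n\geq8k+7$. Take three general linear subspaces $N_i\subset\C P^n$ of complex dimensions at most $(n-1)/2$, with sum $n-1+k$. The standard structure is regular, and the lines meeting all three subspaces are parametrized by $N_3\cap\operatorname{span}(N_1,N_2)=\C P^k$.

Let $V\subset\R^{2k+1}$ be a compact domain. The boundary connected sum of $\C P^k\times[0,1]$ with $V$, carrying a constant family over $V$, is a normal bordism from $\C P^k$ to $\C P^k\#\partial V$. Hence for $k=1$ the space of $J$-lines meeting the three subspaces can be a surface of any genus. For $k\geq2$, taking for $V$ a regular neighborhood of a $2$-complex shows that it can have any finitely presented fundamental group.

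\section{Changing the almost complex structure: the local picture}\label{sec:local}

In this section we collect several ways to alter $J$ while keeping control of all its curves. Almost complex structures are always smooth, and norms refer to a fixed metric. For a $J$-antilinear endomorphism field $S$, we set
$$J[S]:=e^{JS}J=J+S+O(|S|^2).$$
This is an almost complex structure, and every structure $C^0$-close to $J$ has this form.

\subsection{Compactness}
Call $J$ {\bf $\Lambda$-tame} if $|J|\leq\Lambda$ and $\omega(v,Jv)\geq\Lambda^{-1}|v|^2$. For a stable map $u$, let $\mu_u=u_*(u^*\omega)$, a measure on $M$. We need Gromov compactness in the $C^0$ topology for structures that do not converge; compare the bubbling analysis of quasiregular curves in \cite{PP}.

\begin{lem}\label{lem:compact}
Let $J_k$ be $\Lambda$-tame and $u_k\in\bM(J_k)$. Then a subsequence converges in the $C^0$ Gromov topology to a continuous stable map $u$ of class $W^{1,2}$, which represents $A$ and satisfies the constraints. Away from the nodes the convergence is also weak in $W^{1,2}_{loc}$. Moreover $\mu_{u_k}\to\mu_u$ weakly, and $|du|^2\leq Cu^*\omega$.
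\end{lem}

\begin{proof}
We have $|du_k|^2\leq Cu_k^*\omega$. A loop of small length $\ell$ bounds a disc of area $O(\ell^2)$, and $\omega$ vanishes on spheres of small area. So if $u_k$ has small energy on a disc or cylinder, then the energy of each subdisc or subcylinder is at most a constant times the sum of the squared lengths of its boundary circles. The constants depend on $J_k$ only through $\Lambda$.

Integrating this differential inequality gives Morrey decay on discs, and hence a uniform H\"older bound. It also gives exponential decay on cylinders and a positive lower bound for the energy of a bubble. For $C^0$ convergence, these three statements are the only analytic input to the construction of the bubble tree in \cite[Ch.~4, 5]{MS} or \cite{IS}. They also show that the bubbles connect and that no energy is lost at the nodes. The last two claims follow because energy is lower semicontinuous, and pullbacks of two-forms converge as measures under uniform and weak $W^{1,2}$ convergence.
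\end{proof}

\begin{lem}\label{lem:stable}
Let $J$ be tame, let $\Lambda>0$, and let $\cU$ be a $C^0$-neighborhood of $\bM(J)$. There is $\theta>0$ such that $u\in\cU$ whenever $u\in\bM(J')$ for a $\Lambda$-tame $J'$ and $\int|\db_Ju|^2\leq\theta$.

In particular, if a closed set is disjoint from all curves in $\bM(J)$, then sufficiently $C^0$-small changes of $J$ supported in that set do not change $\bM(J)$.
\end{lem}

\begin{proof}
If $\int|\db_Ju_k|^2\to0$, the limit in Lemma~\ref{lem:compact} is $J$-holomorphic. For the second claim, let $\cU$ consist of the maps that avoid the closed set.
\end{proof}

\subsection{Clean families}
Let $\Si$ be an embedded marked $J$-holomorphic sphere with $T\Si\cap TN_i=0$ at $z_i$, and let $\nu$ be its normal bundle. The {\bf normal operator} $D$ is the real linear Cauchy-Riemann operator on sections $\xi$ of $\nu$ with $\xi(z_i)$ in the image of $TN_i$. It has index $d$. Its kernel and cokernel are those of the linearized constrained problem, modulo reparametrization.

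A {\bf cokernel form} is a section $\psi$ of $(\Lambda^{0,1}\otimes\nu)^*$ that annihilates the image of $D$. Cokernel forms are smooth apart from simple poles at the marked points, and they satisfy unique continuation. A {\bf potential} is a real linear bundle map $\nu\to\Lambda^{0,1}\otimes\nu$. The {\bf defect} of an antilinear field $S$ along $\Si$ is the section $v\mapsto\frac12S(Jv)\bmod T\Si$ of $\Lambda^{0,1}\otimes\nu$.

If $S$ vanishes along $\Si$, then passing from $J$ to $J[S]$ adds to $D$ the potential that sends $\xi$ to the defect of $\nabla_\xi S$. Thus, where a family of curves sweeps out a submanifold, any family of potentials annihilating the tangent space of the family is realized by changing the normal derivative of $J$.

A family $\{\Si_b\}_{b\in B}$ of such spheres is {\bf clean} if $T_bB\to\ker D_b$ is an isomorphism for every $b$. A marked map $u$ that satisfies the constraints and is $C^0$-close to a compact part of a clean family can be written as $u=\exp_b(\eta)$. Here $\eta$ consists of a vector field along a parametrization of $\Si_b$, tangent to $N_i$ at $z_i$, and a finite dimensional variation of the complex structure of the marked domain. We take $\eta$ to be $L^2$-orthogonal to the kernel of the linearized operator. Then
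\begin{equation}\label{eq:apriori}
\|\eta\|_{W^{1,4}}\leq C\|\db_Ju\|_{L^4}
\end{equation}
if the left side is small. By the Calder\'on-Zygmund inequality, it is small when $\eta$ is $C^0$-small and $u$ is holomorphic for a structure $C^0$-close to $J$.

\begin{lem}\label{lem:onejet} {\bf (Changing the linearized operator)}
Let $J$ be regular, with curves as above that sweep out a submanifold of $M\setminus N$. Let $J_\tau$, $\tau\in[0,1]$, be a smooth path of structures defined near these curves, starting at $J$ and constant along the curves and near $N$. Assume that all its normal operators are surjective. Then there is a tame $J'$ with $\bM(J')=\cM(J)$ that equals $J_1$ near the curves. It differs from $J$ only close to the curves, and only where the path is not constant.
\end{lem}

\begin{proof}
Suppose the conclusion holds for $J_\tau$. Interpolate from $J_\tau$ to $J_{\tau+\sigma}$ by a cutoff in a thin neighborhood of the curves. The change is bounded by $C\sigma$ times the distance to the curves, with $C$ depending only on the path. If the neighborhood is thin enough, then by Lemma~\ref{lem:stable} every new curve is $\exp_b(\eta)$ with $\eta$ small. Now \eqref{eq:apriori} gives $\|\eta\|_{W^{1,4}}\leq C\sigma\|\eta\|_{W^{1,4}}$. So $\eta=0$ for a step size $\sigma$ independent of $\tau$, and finitely many steps suffice.
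\end{proof}

The next lemma allows a cutoff function $\varphi$ with no bound on its derivatives.

\begin{lem}\label{lem:barrier} {\bf (Perturbations with a sign)}
Let $\{\Si_b\}_{b\in B}$ be a clean family for $J$, and let $Y\subset M\setminus N$ be closed. Near the part of the family in $Y$, consider antilinear fields $T_1,\dots,T_c$ and a smooth $\R^c$-valued function $s$ with constant value $s(b)$ on each $\Si_b$. For $e\in\R^c$ write $T_e=\sum e_jT_j$, with defect $t_{b,e}$ along $\Si_b$. Assume that for unit vectors $e$ there are cokernel forms $\psi_{b,e}$, continuous in $(b,e)$, with
$$\langle\psi_{b,e},t_{b,e}\rangle>0\quad\text{at every point of }\Si_b\cap Y .$$
Then each compact $B_0\subset B$ has a $C^0$-neighborhood $\cU$ and a constant $\e_0>0$ with the following property. Suppose $\varphi:M\to[0,\e_0]$ is supported in $Y$ and
$$|S-\varphi T_s|\leq\e_0\varphi|s| .$$
Then the $J[S]$-curves in $\cU$ are exactly the $\Si_b\in\cU$ on which $\varphi s$ vanishes identically.
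\end{lem}

\begin{proof}
Those $\Si_b$ are clearly $J[S]$-curves. Conversely, let $u=\exp_b(\eta)$ be a $J[S]$-curve. Write $s(b)=\sigma e$ with $\sigma\geq0$ and $|e|=1$, and abbreviate $\varphi\circ u$ to $\varphi$. Since $|s(u)-s(b)|\leq C|\eta|$, the equation reads
$$\db_Ju=-\varphi\,(\sigma t_{b,e}+R),\qquad |R|\leq C\big(\e_0\sigma+\sigma|\nabla\eta|+|\eta|+|\eta||\nabla\eta|\big).$$
For small $\e_0$, \eqref{eq:apriori} gives
\begin{equation}\label{eq:etabound}
\|\eta\|_{W^{1,4}}\leq C\sigma\|\varphi\|_{L^4},
\end{equation}
and so $|\eta|\leq C\e_0\sigma$. Using H\"older's inequality and $\|\varphi\|_{L^{4/3}}\|\varphi\|_{L^4}\leq\e_0\int\varphi$, we obtain
\begin{equation}\label{eq:Rbound}
\int\varphi|R|\leq C\e_0\sigma\int\varphi .
\end{equation}

In the chart we have $\db_Ju=L_\eta\eta$, where $L_\eta$ is the average of the linearizations along the segment from $0$ to $\eta$. The first order coefficients of $L_\eta-L_0$ are small in $W^{1,4}$, and its other coefficients are small in $L^4$. Hence $L_\eta-L_0$ is small as an operator $W^{1,3}\to L^3$. On the orthogonal complement $H$ of its kernel, $L_0$ is injective with closed range. So some $\psi'$ that is $L^{3/2}$-close to $\psi_{b,e}$ annihilates $L_\eta(H)$.

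Away from the marked points, $\psi'$ solves the adjoint equation up to a small element of the finite dimensional space $\ker L_0$. Interior elliptic estimates show successively that $\psi'-\psi_{b,e}$ is locally small in $W^{1,12/11}$, in $W^{1,3/2}$, and in $W^{1,12/5}\subset C^0$. Therefore $\langle\psi',t_{b,e}\rangle\geq\kappa>0$ on the support of $\varphi$, with $\kappa$ uniform. By \eqref{eq:Rbound},
$$0=-\int\langle\psi',\db_Ju\rangle\geq(\kappa-C\e_0)\,\sigma\int\varphi .$$
Thus $\sigma\varphi\equiv0$, and \eqref{eq:etabound} gives $\eta=0$.
\end{proof}

\subsection{Totally real submanifolds}
We call a submanifold $Z$ totally real if $TZ\cap JTZ=0$; its dimension may be less than $n$.

\begin{lem}\label{lem:diffeo}
Let $J$ be tame, and let $J_\tau$ be a path of tame complex structures on $TM|_Z$ starting at $J$. Assume that $Z$ is totally real for each $J_\tau$ and that the path is constant outside a compact set. Then there is a diffeomorphism $\Phi$ of $M$, supported arbitrarily close to that set and fixing $Z$ pointwise, such that $\Phi_*J$ is tame and equals $J_1$ along $Z$.
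\end{lem}

\begin{proof}
The automorphisms of $T_xM$ that fix $T_xZ$ pointwise act transitively on the complex structures for which $T_xZ$ is totally real. So $J_\tau=G_\tau JG_\tau^{-1}$ for a smooth path $G_\tau$ of such automorphisms, equal to the identity at $\tau=0$ and outside the compact set. Given $\gamma>0$, choose $\tau:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[\gamma,\infty)$, with $|t\tau'(t)|\leq\gamma$. For $v$ normal to $Z$ set
$$\Phi(\exp_xv)=\exp_x\big(G_{\tau(|v|)}v\big).$$
Then $d\Phi=G_{\tau(|v|)}+O(\gamma)$. For small $\gamma$ the map $\Phi$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. At each point of its support, $\Phi_*J$ is $O(\gamma)$-close to some $J_\tau$, so it is tame.
\end{proof}

\begin{lem}\label{lem:polar} {\bf (Making a submanifold complete pluripolar)}
Let $Z$ be totally real for $J$. Assume that $Z$ immerses in $\R^k$ and that $TM/(TZ\oplus JTZ)$ has a trivial complex summand of rank $k$. Let $Z'\subset Z$ be open and relatively compact. After an arbitrarily $C^0$-small change of $J$, supported arbitrarily close to $\overline{Z'}$, there is an open set $U$ with $U\cap Z=Z'$ on which $J$ is integrable, and a plurisubharmonic function $\Psi$ on $U$ with $\Psi^{-1}(-\infty)=Z'$.
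\end{lem}

\begin{proof}
Write the complex normal bundle as $\C^k\oplus V$. We may take $Z$, $V$, and the immersion $x:Z\to\R^k$ to be real analytic, with $V$ a subbundle of a trivial bundle. They extend holomorphically over a complexification $Z_\C$. By the tubular neighborhood theorem, the total space of $\C^k\oplus V\to Z_\C$ provides an integrable structure near $Z$ that agrees with $J$ along $Z$. Denote the fiber coordinates by $(\zeta,v)$. Near $\overline{Z'}$, the subset $Z\subset Z_\C$ is given by $\operatorname{Im}x=0$.

Choose $q_1$ large and $\sqrt{q_{l+1}}\geq4^lq_l$. Set
$$G(t)=\sum_{l\geq1}e^{-\sqrt{q_l}}\cos(q_lt),$$
with partial sums $G_l$, and apply these functions to $x$ componentwise. On $\R$ the function $G$ is smooth, and it is $C^1$-small for large $q_1$. So translation of $\zeta$ by $G(\operatorname{Re}x)$ is $C^1$-close to the identity. It carries $Z$ to
$$\Gamma=\{\operatorname{Im}x=0,\ \zeta=G(x),\ v=0\}.$$
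Pull back the integrable structure by this translation, and interpolate with $J$ in a thin neighborhood of $\overline{Z'}$. It remains to find $\Psi$ for $\Gamma$.

On $\{|\zeta|<1,\ |\operatorname{Im}x|<1\}$ the functions $p_l=q_l^{-1}\log|\zeta-G_l(x)|-2$ are negative and plurisubharmonic. Hence so is
$$p=\sum_l2^{-l}\max(p_l,-2^l).$$
On $\Gamma$ we have $|\zeta-G_l(x)|\leq2\sqrt k\,e^{-\sqrt{q_{l+1}}}$. So $p_l\leq-2^l$ for all $l$, and $p=-\infty$. If $\operatorname{Im}x=0$ and $\zeta\neq G(x)$, then $|\zeta-G_l(x)|$ has a positive limit. If $\operatorname{Im}x\neq0$, the last term of $G_l$ dominates and $|\zeta-G_l(x)|\to\infty$. In both cases $p$ is finite. Take $\Psi=\max(p,\log|v|)$.
\end{proof}

\section{Normal operators: enlarging the kernel}\label{sec:linear}

From now on we assume \eqref{eq:range} and set $c=d+2$. Among surjective operators, kernels jump in codimension one, which cannot be avoided in families. Among operators of corank $c$ with prescribed kernel, further jumps can be avoided. In this section we show how to pass from the first situation to the second.

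A real vector space $K$ of sections of $\nu$ is called {\bf independent at $z$} if evaluation $K\otimes_\R\C\to\nu_z$ is injective.

\begin{lem}\label{lem:runge}
Let $D$ be a normal operator, and let $O\subset\Si$ be a nonempty open set without marked points.
\begin{enumerate}
\item[(a)] If $D$ is surjective and $z\notin\overline O$ is unmarked, then the sections $\xi$ with $D\xi$ supported in $O$ take every value at $z$.
\item[(b)] Let $K\subset\ker D$ be independent on $O$. If $D\eta=0$ off a finite set and $\eta$ lies pointwise in $K$ on $O$, then $\eta\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A covector $\alpha$ annihilating all these values defines a functional $D\xi\mapsto\alpha(\xi(z))$. It is represented by a solution of $D^*\psi=\alpha\delta_z$ that vanishes on $O$. By unique continuation $\psi=0$, so $\alpha=0$.

(b) On $O$ write $\eta=\sum a_j\xi_j$, for a basis $\xi_j$ of $K$ and real functions $a_j$. Then $\sum\db a_j\otimes\xi_j=0$, so the $a_j$ are locally constant. Apply unique continuation.
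\end{proof}

\begin{dfn}\label{dfn:tidy}
A regular $J$ is {\bf tidy} if the following hold.
\begin{enumerate}
\item[(i)] Every curve in $\cM(J)$ is embedded and meets $N$ only at its marked points. At $z_i$ it meets only $N_i$, and $T\Si\cap TN_i=0$.
\item[(ii)] Distinct curves are disjoint outside $N$.
\item[(iii)] For every curve, $\ker D$ is independent at every unmarked point.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:tidy}
Every regular $J$ is a $C^\infty$-limit of tidy structures.
\end{lem}

\begin{proof}
On universal moduli spaces of simple curves with distinct images, evaluation of points and holomorphic $1$-jets is submersive; see \cite[Sec.~3.4]{MS} and \cite[Sec.~6]{CM}. Each failure of (i) has codimension at least $\min(2n-4,\ \codim N_i-2)>d$. Given (i), a failure of (ii) has codimension $2n-4>2d$ among pairs of curves.

A failure of (iii) is a nonzero pair $\xi,\xi'\in\ker D$ with $\xi(z)+i\xi'(z)=0$. If the pair is linearly dependent, this says that one nonzero kernel element vanishes at $z$. Otherwise $\xi,\xi'$ are pointwise linearly independent over $\R$ on an open set, by Lemma~\ref{lem:runge}(b). In either case a potential can take arbitrary values on the relevant sections over a small open set. By Lemma~\ref{lem:runge}(a), the condition is therefore cut out transversely in the universal space. It imposes $2(n-1)$ equations on at most $3d+1$ parameters, so it does not occur for generic $J$.
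\end{proof}

\begin{lem}\label{lem:enlarge} {\bf (Enlarging the kernel)}
Let $J$ be tidy and $\cM=\cM(J)$. There are smooth families of potentials $P,Q$ over $\cM$, supported away from the marked points and annihilating $T\cM$, with the following properties.
\begin{enumerate}
\item[(a)] The operators $D+\tau P$ and $D+P-\tau Q$ are surjective for $0\leq\tau<1$.
\item[(b)] The kernel of $D^1:=D+P-Q$ is $T\cM\oplus\langle\xi_1,\dots,\xi_c\rangle$ for smooth families of sections $\xi_j$. It is independent at every unmarked point.
\item[(c)] The classes of $Q\xi_1,\dots,Q\xi_c$ form a basis of $\coker D^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $d=0$ or $m\geq3$, we can choose on each curve a disc $\{|\zeta|<1\}$ without marked points, smoothly over $\cM$. The bundle $\nu/(T\cM\otimes\C)$ over these discs has rank $n-1-d\geq2c+d/2$. So there we may split off from $\nu$ a trivial complex subbundle with frame $e_1,\dots,e_c,f_1,\dots,f_c$, with a complement $\nu'\supset T\cM$. We omit $d\bar\zeta$ from the notation, and write $\mathcal Ch=\frac1{\pi\zeta}*h$ for the Cauchy transform.

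Let $\beta$ be a cutoff supported in the unit disc and equal to $1$ for $|\zeta|\leq1/2$, and put $\beta_t(\zeta)=\beta(\zeta/t)$. We will choose $L$ large and then $t$ small. Define a complex linear potential by
$$Pf_j=-\pi t^{-1/2}\zeta\,(\db\beta_t)\,e_j,\qquad Pe_j=0,\qquad P|_{\nu'}=0 .$$
Since $\|P\|_{L^3}=O(t^{1/6})$, the operators $D+\tau P:W^{1,3}\to L^3$ have uniformly bounded right inverses for $0\leq\tau\leq1$.

Let $O=\{|\zeta|\leq t/L\}$. Choose a smooth $\alpha$ supported in the interior of $O$ with $\int\alpha=1$ and $0\leq\alpha\leq CL^2/t^2$, and put $g_j=t^{1/2}\alpha f_j$. For $a\in C^0(O,\R^c)$ we now solve
\begin{equation}\label{eq:source}
(D+P)\eta=\sum_ja_jg_j .
\end{equation}
Assume $\|a\|_{C^0}\leq1$, and set
$$\bar a=\int\alpha a,\qquad k_j=\mathcal C(\alpha a_j),\qquad l_j=\mathcal C(\pi\zeta k_j\db\beta_t).$$
On the support of $\db\beta_t$ we have $\pi\zeta k_j=\bar a_j+O(1/L)$. Hence
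$$l_j=\bar a_j\beta_t+O(1/L),\quad |l_j|\leq C\min(1,t/|\zeta|),\quad |k_j|\leq C\min(L/t,1/|\zeta|).$$
Consider $\eta^0=\beta\sum_j(t^{1/2}k_jf_j+l_je_j)$. The terms $(\db l_j)e_j$ cancel $P\eta^0$, so $\eta^0$ solves \eqref{eq:source} up to terms from $\db\beta$ and from the zeroth order part of $D$. These have $L^3$-norm at most $C_Lt^{1/6}$. The right inverse therefore gives a solution $\eta_a$, linear in $a$, with $|\eta_a-\eta^0|\leq C_Lt^{1/6}$. All other solutions differ from it by elements of $T\cM$.

Let $\xi_j$ be $\eta_a$ for $a$ the $j$-th constant basis vector. On $O$ it is close to $e_j$ modulo the complex span of $f_1,\dots,f_c$. Thus $T\cM\oplus\langle\xi_1,\dots,\xi_c\rangle$ is independent on $O$. Let $\lambda:\nu|_O\to\R^c$ be the real linear map that sends $\xi_j$ to the $j$-th basis vector and annihilates $\nu'$ and all $f_j$, $if_j$, $ie_j$. The operator
$$\Theta a=\lambda(\eta_a|_O)\quad\text{on }C^0(O,\R^c)$$
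fixes the constants and satisfies $\Theta a=\bar a+O(1/L+C_Lt^{1/6})$. So we can arrange that it induces an operator of norm less than $1$ modulo constants.

Put $Q=\sum_jg_j\otimes\lambda_j$. If $(D+P-\tau Q)\eta=0$, then $a=\lambda(\eta)$ satisfies $a=\tau\Theta a$. For $\tau<1$ this forces $a=0$ and $\eta\in T\cM$, which proves (a) because the index is $d$. For $\tau=1$ it forces $a$ to be constant, which gives the kernel in (b). If $D^1\eta=\sum a'_jQ\xi_j$ with $a'\in\R^c$, then $a=\lambda(\eta)$ satisfies $a=\Theta a+a'$. So $a$ is constant and $a'=0$. This proves (c).

Finally, perturb the $g_j$ slightly in the interior of $O$, and redefine $\xi_j$ and $\lambda$ accordingly. All of the above persists. By Lemma~\ref{lem:runge}(a), this varies the values of the $\xi_j$ freely modulo $T\cM$ at each unmarked point outside $O$. Failure of independence has codimension $2(n-2d-2)>d+2$, so a generic perturbation completes (b).
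\end{proof}

\begin{lem}\label{lem:generic}
Let $D_w$ be normal operators parametrized by a compact manifold of dimension $d+1$. Let $K_w\subset\ker D_w$ be a subbundle of rank $d+c$ that is independent on an open set $O$ of unmarked points meeting every curve. After adding an arbitrarily small potential that is supported in $O$ and annihilates $K$, we have $\ker D_w=K_w$ for all $w$, and no nonzero cokernel form vanishes at an unmarked point.
\end{lem}

\begin{proof}
Consider the equation $(D_w+P)\xi=0$ for a unit vector $\xi$ orthogonal to $K_w$. By Lemma~\ref{lem:runge}(b), a solution is pointwise outside $K_w$ on a dense open subset of $O$. There $P\xi$ can be varied freely, so no nonzero cokernel form annihilates all variations. Hence the universal solution space is cut out transversely. On $K_w^\perp$ the operator has index $-c$. So for generic $P$ the solution space has dimension $(d+1)-c-1<0$.

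Now assume $\ker D_w=K_w$, and consider the condition $\psi(z)=0$ for a unit cokernel form $\psi$. Let $v$ be a vector at $z$ that is annihilated by all first order variations of $\psi(z)$. In particular, all cokernel forms annihilate $v$, so there is a solution of $D_wG=v\delta_z$. The variation of $\langle\psi(z),v\rangle$ caused by a potential $P$ is $-\int\langle\psi,PG\rangle$. Since this vanishes for every allowed $P$, the section $G$ lies pointwise in $K_w$ on $O\setminus\{z\}$. By Lemma~\ref{lem:runge}(b), $G\in K_w$ and $v=0$. So this condition is also cut out transversely. It imposes $2(n-1)$ equations on $(d+1)+2+(c-1)=2d+4$ parameters, and hence does not occur generically.
\end{proof}

\section{A finite dimensional model along a bordism}\label{sec:model}

Fix a tidy $J$ and a normal bordism $W$ from $\cM=\cM(J)$ to $X$. Discard the closed components of $W$, and let $W^+$ be $W$ with collars attached along $\cM$ and $X$. We shorten these collars whenever convenient. In this section we put $J$ into a normal form along $W^+$ without changing its moduli space.

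\subsection{A clean family}\label{subsec:family}
Apply Lemma~\ref{lem:enlarge}. Small $J$-holomorphic discs through $N_i$ form a manifold, because a Cauchy-Riemann operator on a disc remains surjective after finitely many jet conditions are imposed. For the same reason, their values at finitely many unmarked points can be varied freely. So near $\cM\subset W^+$ we can choose a family that extends $\cM$, has derivative $\xi_1$ in the direction pointing into $W$, and is $J$-holomorphic near the marked points. Extend it over $W^+$ in the given homotopy class, with distinct images of the marked points.

We use Gromov's $h$-principle \cite[3.4.2]{PDR}, \cite[Ch.~16]{EM} in the following form. A family of maps $S^2\to M$ in class $A$, covered by bundle monomorphisms $TS^2\to TM$ on which $\omega$ is positive, can be $C^0$-approximated by a family of symplectic immersions. This holds relative to a closed set of parameters near which the maps are already symplectic immersions covered by their differentials.

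The required monomorphisms exist, since at each point they form a space homotopy equivalent to $S^{2n-1}$. After applying the $h$-principle, compose with a family of Hamiltonian diffeomorphisms supported near the marked points. This restores the constraints and makes the tangent planes there $J$-complex, as the space of symplectic planes retracts onto the space of complex lines. A $C^1$-small change then makes the family $J$-holomorphic near the marked points.

Since $\codim N_i>d+3$, general position gives condition (i) of Definition~\ref{dfn:tidy} for all members $\Si_w$. Choose $r>0$ small and put
$$\varrho=\operatorname{dist}(\cdot,N)/r\qquad(\varrho\equiv\infty\text{ if }m=0).$$
Then for $0<a\leq6$ the set $\Si_w\cap\{\varrho\leq a\}$ consists of $m$ holomorphic discs, and $P,Q$ are supported in $\{\varrho>6\}$. As $2(d+3)<2n$, a further perturbation, fixed near $\cM$ and keeping these discs holomorphic, makes the part of the family in $\{\varrho\geq1\}$ embedded. Denote this submanifold of dimension $d+3$ by
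$$Z\subset M .$$

Choose a tame complex structure $J_B$ on $TM|_Z$ that makes the curves complex and equals $J$ over $\cM$ and near $\{\varrho\leq5\}$; the pointwise space of choices is contractible. Extend $\xi_2,\dots,\xi_c$ over $W^+$ as normal fields that satisfy the linearized constraints and solve the linearized equation on the discs. By general position,
$$K=TW^+\oplus\langle\xi_2,\dots,\xi_c\rangle$$
is independent at every point of $Z$. Indeed, dependence has codimension at least $2(n-2d-2)>d+3$. To achieve transversality we vary the discs, the fields $\xi_j$, and the structure $J_B$ outside the discs.

Using $\xi_2,\dots,\xi_c$, thicken the family to one over
$$B=W^+\times\{y\in\R^{c-1}\mid |y|\text{ small}\}.$$
We keep it $J$-holomorphic near $\{\varrho\leq5\}$ and embedded in $\{\varrho\geq1\}$. Extend $J_B$ to a tame structure near this family, equal to $J$ on $\{\varrho\leq5\}$, for which every $\Si_b$ is holomorphic. Its normal operators satisfy $T_bB\subset\ker D_b$.

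By changing the normal derivative of $J_B$, we first arrange $D_b=D^1$ over $\cM$, and then apply Lemma~\ref{lem:generic} over $W^+$ with $O=\{\varrho>5\}$. After shrinking $B$ around $W^+$, the following hold.
\begin{itemize}
\item The family $B$ is clean for $J_B$.
\item Nonzero cokernel forms vanish nowhere on $\{\varrho\geq1\}$.
\item Over $\cM$, the operator $D_b$ is as close to $D^1$ as we wish.
\end{itemize}

\subsection{The obstruction bundle}
Let $\cO\to B$ be the bundle of cokernels, of rank $c$. Over $W$ we have $\Ind=TW+\R^{c-1}-\cO$. So the normal structure $TW\cong\Ind+\R$ is a stable trivialization of $\cO$. Over $\cM$ it is homotopic to the trivialization by the basis $[Q\xi_j]$, because Lemma~\ref{lem:enlarge} joins $D$ to $D^1+\e Q$ through surjective operators with kernel $T\cM$. Since $c>\dim W$, the stable trivialization is represented by an isomorphism $\cO\cong\R^c$ extending this basis.

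Fix a smooth $\rho:M\to[0,1]$ that is positive exactly on $\{\varrho>4\}$. Let $\psi^\sharp$ denote the metric dual of a cokernel form $\psi$. The map $\psi\mapsto[\rho\psi^\sharp]\in\cO_b$ is an isomorphism, as one sees by pairing with $\psi$. Let $\psi_{b,e}$ correspond to $e\in\R^c$. Near the family in $\{\varrho\geq1\}$, choose $J_B$-antilinear fields $T_j$ such that $T_e$ has defect $t_{b,e}=\psi_{b,e}^\sharp$. The positivity hypothesis of Lemma~\ref{lem:barrier} then holds with $Y=\{\varrho\geq2\}$.

Perturb $T_1$ slightly, so that its defect is nowhere in $TW^+\otimes\C$ along $Z$. This is possible because $2(n-d-2)>d+3$. Positivity persists, and $e\mapsto[\rho t_{b,e}]$ remains close to the identity.

Let $h:W^+\to[-1,1]$ equal the collar coordinate near $\cM$, be negative on the outer collar at $\cM$, and be positive on the rest of $W^+\setminus\cM$. Set
$$s:B\to\R^c,\qquad s(w,y)=(h(w),y).$$
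We regard functions on $B$ as functions near $Z$ by means of a tubular retraction onto the embedded family. Along $Z$ we have $T_s=hT_1$.

\begin{lem}\label{lem:form}
There are $\e_1>0$ and two-forms $\Omega_\pm$ near $Z$ that vanish on $TZ$, with the following property. At a point of $Z$, suppose that $0\leq a\leq\e_1$ and $|S\mp aT_1|\leq\e_1a$. Then
$$\Omega_\pm(v,J_B[S]v)\geq\e_1\big(|v^\nu|^2+a|v|^2\big),$$
where $v^\nu$ is the image of $v\in TM$ in $\nu$. In particular, $Z$ is totally real for $J_B[S]$ where $a>0$.
\end{lem}

\begin{proof}
The conditions are convex, so we may work locally. Since $TW^+$ is independent, it is isotropic for the K\"ahler form $\omega_\nu$ of some Hermitian metric on $\nu$. Let $\alpha$ be a complex linear covector that is nonzero on $T\Si$. Let $\vartheta$ be a complex linear covector on $\nu$ that vanishes on $TW^+$ but not on the defect of $T_1$. Since $T_1$ is antilinear, we can rescale $\vartheta$ so that $\alpha(v)\vartheta(T_1v)=|v|^2$ for $v\in T\Si$. Put
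$$\Omega_\pm=\omega_\nu\pm\operatorname{Re}(\alpha\wedge\vartheta).$$
These forms vanish on $TZ$. Moreover $\Omega_\pm(v,J_Bv)\geq C^{-1}|v^\nu|^2$ and $\Omega_\pm(v,\pm T_1v)=|v|^2+O(|v^\nu||v|)$. The inequality follows for small $\e_1$.
\end{proof}

\begin{prp}\label{prp:normalform} {\bf (Normal form along the bordism)}
For every small $\e>0$ there is a tame $J_1$ with $\bM(J_1)=\cM$ that equals $J$ on $\{\varrho\leq4\}$ and equals $J_B[\e\rho T_s]$ near $Z$.
\end{prp}

\begin{proof}
Put $J^*=J_B[\e\rho T_s]$. It agrees with $J$ on $\{\varrho\leq4\}$ and along the curves of $\cM$. On these curves its normal operator is $D_b+\e Q'$, where $Q'$ annihilates $T\cM$ and $[Q'\xi_j]$ is close to $[Q\xi_j]$. Consider the piecewise linear path
$$D\ \to\ D+P\ \to\ D^1+\e Q\ \to\ D_b+\e Q\ \to\ D_b+\e Q' .$$
Its first two segments are surjective by Lemma~\ref{lem:enlarge}. The last two consist of operators $D''+\e Q''$, where $(D'',Q'')$ ranges over a compact set, $\ker D''=K$, and $Q''$ maps $K$ onto $\coker D''$. These are surjective for small $\e$. By Lemma~\ref{lem:onejet}, we obtain a structure $\tilde J$ with moduli space $\cM$ that equals $J^*$ near the curves of $\cM$.

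For small $h_0>0$, the structures $\tilde J$ and $J^*$ agree along
$$Z_*=Z\cap\big(\{\varrho\leq4\}\cup\{|h|\leq h_0\}\big).$$
By Lemma~\ref{lem:form}, $Z\setminus Z_*$ is totally real for $J^*$. The complex structures for which a given $(d+3)$-plane fails to be totally real have codimension $2(n-d-2)>\dim Z+1$. Hence an arbitrarily $C^0$-small change makes $\tilde J$ agree with $J^*$ along a neighborhood of $Z_*$ in $Z$, and makes $Z\setminus Z_*$ totally real for $\tilde J$. By the same count and the contractibility of the space of tame structures, $\tilde J$ and $J^*$ are then joined along $Z\setminus Z_*$ by a path as in Lemma~\ref{lem:diffeo}. We cut off this path near the outer ends of the collars.

Push $\tilde J$ forward by the resulting diffeomorphism. Its support avoids $N$ and the curves of $\cM$, so the moduli space is unchanged. The new structure equals $J^*$ along $Z$, and one more $C^0$-small change makes it equal to $J^*$ near $Z$. Both small changes are supported in $\{\varrho\geq4\}$ away from the curves of $\cM$. By Lemma~\ref{lem:stable}, they do not alter the moduli space either.
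\end{proof}

\section{Performing the surgery}\label{sec:surgery}

We keep the notation of Section~\ref{sec:model}. We first make all spheres over $W$ holomorphic, and then use a small perturbation to select those over $X$.

Choose compact neighborhoods $W_0\subset W_1$ of $W$, with $W_0$ in the interior of $W_1$ and $W_1$ in the interior of $W^+$. Apply Lemma~\ref{lem:barrier} to $J_B$, $s$, and $B_0=W_1$, obtaining $\e_0$ and an open set $\cU$. Fix $\e<\frac12\min(\e_0,\e_1)$ and $J_1$ as in Proposition~\ref{prp:normalform}. Shrink $\cU$ so that its curves lie in the region where $J_1=J_B[\e\rho T_s]$.

\begin{prp}\label{prp:flat} {\bf (Making the bordism holomorphic)}
There is a tame $J_2$ with $\bM(J_2)\subset\cU$ that is given in this region by
$$J_2=J_B[\chi(\varphi T_s+E)].$$
Here $\varphi$ is supported in $\{\varrho\geq2\}$ and satisfies $\e\rho\leq\varphi\leq\e_0$, and $|E|\leq\e_0\varphi|s|$. The function $\chi$ takes values in $[0,1]$ and vanishes near
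$$Z_0=Z\cap\{\varrho\geq2,\ w\in W_0\}.$$
\end{prp}

\begin{proof}
\underline{Construction}: Let $0<\delta\leq h_1$ be small. Choose a function $\rho':M\to[0,1]$, supported in the above region and in $\{\varrho\geq2\}$, that is positive on $Z\cap\{\varrho>2,\ w\in W_1\}$. Set $\varphi=\e\rho+\delta\rho'$ and
\begin{align*}
Z'&=Z\cap\{\varrho>5/2,\ |h|>h_1/2,\ w\in\operatorname{int}W_1\},\\
Z''&=Z\cap\{\varrho\geq3,\ |h|\geq h_1,\ w\in W_0\}\subset Z'.
\end{align*}
By Lemma~\ref{lem:form}, $Z$ is totally real for $J_B[\varphi T_s]$ near $\overline{Z'}$.

The manifold $W^+$ immerses in $\R^{2d+1}$, by Whitney's theorem if $d>0$, and because it is a union of intervals if $d=0$. Since $S^2\times\R$ embeds in $\R^3$, the manifold $Z\subset W^+\times S^2$ immerses in $\R^{2d+3}$. Its complex normal bundle has rank
$$n-d-3\geq(2d+3)+\lfloor(d+3)/2\rfloor,$$
and so has a trivial summand of rank $2d+3$. Lemma~\ref{lem:polar} therefore provides $E$ with $|E|\leq\delta\varphi|s|$, an open set $U$ with $U\cap Z=Z'$, and a function $\Psi$ on $U$. This function is plurisubharmonic for $J_B[\varphi T_s+E]$ and satisfies $\Psi^{-1}(-\infty)=Z'$.

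Let $\chi_k$ vanish near $Z_0$ and equal $1$ outside its $1/k$-neighborhood. Define
$$J_{\delta,k}=J_B[\chi_k(\varphi T_s+E)],$$
extended by $J_1$. These structures are $\Lambda$-tame for a fixed $\Lambda$. Outside the $1/k$-neighborhood of $Z''$ they satisfy
\begin{equation}\label{eq:close}
|J_{\delta,k}-J_1|\leq C(h_1+1/k).
\end{equation}
Indeed, where $\chi_k=1$ the difference is $O(\delta)$, and within distance $1/k$ of $Z_0\setminus Z''$ either $|s|\leq h_1+C/k$ or $\rho=0$. We claim that $J_2=J_{\delta,k}$ works if we choose first $h_1$ small, then $\delta$ small, and then $k$ large.

\medskip
\underline{Limits inside $Z$}: We will use the following observation twice.

\smallskip
$(*)$ \emph{Let $u_i$ be holomorphic for structures $J_{\delta_i,k_i}$. Suppose that on a connected open set they converge, locally uniformly and weakly in $W^{1,2}_{loc}$, to a map $u$ into $Z\cap\{h\neq0\}$. Then $u$ is a $J_B$-holomorphic map into a single $\Si_w$.}
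\smallskip

To prove this, take the form $\Omega_\pm$ of Lemma~\ref{lem:form} corresponding to the sign of $h$. For a compactly supported $f\geq0$ we have $\int fu_i^*\Omega_\pm\to\int fu^*\Omega_\pm=0$. The inequality of that lemma holds along $u_i$ with $a_i=(\chi_{k_i}\varphi|h|)\circ u_i$, up to an error $o(1)|du_i|^2$. So $|du_i^\nu|^2$ and $a_i|du_i|^2$ tend to zero in $L^1_{loc}$. The first limit says that $du$ is tangent to the curves of the family, so that $w\circ u$ is constant. The second says that $\db_{J_B}u=0$.

\medskip
\underline{The limit $k\to\infty$}: Fix $\delta$, and suppose there are $u_k\in\bM(J_{\delta,k})\setminus\cU$ for infinitely many $k$. Let $u$ be a limit as in Lemma~\ref{lem:compact}. Take $\theta$ from Lemma~\ref{lem:stable} for $J_1$, $\Lambda$, and $\cU$. By \eqref{eq:close},
$$\theta\leq\limsup_k\int|\db_{J_1}u_k|^2\leq Ch_1^2+C\mu_u(Z''),$$
with $C$ independent of $h_1$ and $\delta$. We fix $h_1$ once and for all so that $Ch_1^2<\theta$. Then $\mu_u(Z'')>0$.

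Consequently, on some sphere of the domain, $u^{-1}(U)$ has a component $V$ on which $u$ is nonconstant and in which $u^{-1}(Z')$ has positive measure. On $V\setminus u^{-1}(Z')$ the map $u$ is holomorphic for the integrable structure on $U$. So $\Psi\circ u$ is upper semicontinuous, and it is subharmonic off the closed set where it equals $-\infty$. It therefore satisfies the local sub-mean-value inequality everywhere on $V$. Being $-\infty$ on a set of positive measure, it is identically $-\infty$. That is, $u(V)\subset Z'$.

By $(*)$ and removal of singularities at the nodes, $u|_V$ is a nonconstant holomorphic map to the connected surface $\Si_w\cap U=\Si_w\cap\{\varrho>5/2\}$, for some $w\in W_1$ with $|h(w)|>h_1/2$. This map is proper, hence surjective. Thus
\begin{equation}\label{eq:covers}
\mu_u\geq\omega|_{\Si_w\cap\{\varrho>5/2\}} .
\end{equation}

\medskip
\underline{The limit $\delta\to0$}: Suppose that the above happens for a sequence $\delta\to0$. By a diagonal argument, there are curves $v_\delta\in\bM(J_{\delta,k(\delta)})\setminus\cU$ converging to a stable map $v$ that satisfies \eqref{eq:covers} for some $w\in W_1$ with $h(w)\neq0$.

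On $\{\varrho<4\}$ the structures converge uniformly to $J$, so $v$ is $J$-holomorphic there. Its image contains an annulus in each of the discs of $\Si_w\cap\{\varrho<4\}$. By unique continuation and properness, it covers these discs. Hence $\mu_v\geq\omega|_{\Si_w}$. Both measures have mass $\omega(A)$, so they are equal, and $v$ maps into $\Si_w$.

By $(*)$, $v$ is holomorphic, and it has degree one. The sphere $\Si_w$ meets $N_i$ only at its $i$-th marked point, so the marked points of $v$ have these distinct images. Stability then excludes constant components. Therefore $v$ is the marked curve $\Si_w$, which lies in the open set $\cU$. This contradicts $v_\delta\notin\cU$.
\end{proof}

\begin{thm}\label{thm:main} {\bf (Surgery on moduli spaces)}
Assume \eqref{eq:range}, and let $J$ be regular. Let $X$ be a closed, possibly empty, $d$-manifold with a normal structure that is normally bordant to $\cM(J)$. Then there are a regular $\omega$-tame $J'$ and a diffeomorphism $\cM(J')\cong X$ under which the normal structures are homotopic.
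\end{thm}

\begin{proof}
A $C^\infty$-small change of $J$ changes $\cM(J)$ only by an isotopy, so by Lemma~\ref{lem:tidy} we may assume that $J$ is tidy. Carry out the constructions of Section~\ref{sec:model}, and take $J_2$ from Proposition~\ref{prp:flat}. By Lemma~\ref{lem:barrier}, $\bM(J_2)$ is a compact set of curves $\Si_b\in\cU$.

Let $h':W^+\to\R$ vanish transversely along $X$, be positive on the outer collar at $X$, and be negative elsewhere. We may take $h'-h$ supported in the interior of $W_0$. For a cutoff $\kappa(y)$ equal to $1$ near $0$, set
$$s'(w,y)=\big(h(w)+\kappa(y)(h'(w)-h(w)),\ y\big).$$
This section of $\cO=\R^c$ is transverse to zero, with zero set $X$. Choose the support of $\kappa$ so small that $\operatorname{supp}(s'-s)$ has a compact neighborhood $B'\subset B$ for which $\chi=0$ near $\Si_b\cap\{\varrho\geq2\}$ whenever $b\in B'$. Note that $\operatorname{supp}(s'-s)$ contains $\cM$ and $X$. For small $\e'>0$, define the tame structure
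$$J'=J_B\big[\chi(\varphi T_s+E)+\e'(1-\chi)\rho T_{s'}\big],$$
extended by $J_2$. As $\e'\to0$, the elements of $\bM(J')$ approach $\bM(J_2)$, by Lemma~\ref{lem:stable}.

Near the curves of $\bM(J_2)$ with $b\notin\operatorname{int}B'$, we have $s'=s$. There Lemma~\ref{lem:barrier} applies with the function $\chi\varphi+\e'(1-\chi)\rho$, which is positive on $\{\varrho>4\}$. Since $s\neq0$ there, no $J'$-curves lie near these curves.

Near the curves with $b\in B'$, we have $J'=J_B[\e'\rho T_{s'}]$. Lemma~\ref{lem:barrier}, now applied to $s'$ and $B'$, shows that for small $\e'$ the $J'$-curves there are exactly the $\Si_b$ with $s'(b)=0$. Thus
$$\bM(J')=\{\Si_b\mid b\in X\}.$$

The normal operator of such a curve is $D_b+\e'Q''$. The map $T_bB\to\cO_b$ induced by $Q''$ is $ds'$ followed by an automorphism close to the identity. So these operators are surjective for small $\e'$, and $J'$ is regular. The normal structure of $\cM(J')$ is the one given by the exact sequence
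$$0\to TX\to TB\xrightarrow{\ ds'\ }\cO\to0 .$$
By our choice of the trivialization of $\cO$, this is the structure that $X$ inherits as a boundary of $W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Abouzaid and S.~Bai, \emph{Bordism and resolution of singularities}, arXiv:2412.04451, 2024.

\bibitem{AMS} M.~Abouzaid, M.~McLean, and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320, 2021.

\bibitem{BH} C.~B\"ar and B.~Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem{DF} K.~Diederich and J.~E. Forn{\ae}ss, \emph{Smooth, but not complex-analytic pluripolar sets}, Manuscripta Math. \textbf{37} (1982), 121--125.

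\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics, vol.~48, American Mathematical Society, 2002.

\bibitem{Fil} B.~Filippenko, \emph{Polyfold regularization of constrained moduli spaces}, arXiv preprint, 2018.

\bibitem{Gr85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{PDR} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HQ} A.~Hatcher and F.~Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans. Amer. Math. Soc. \textbf{200} (1974), 327--344.

\bibitem{HWZ} H.~Hofer, K.~Wysocki, and E.~Zehnder, \emph{Polyfold and Fredholm Theory}, arXiv:1707.08941, 2017.

\bibitem{IS} S.~Ivashkovich and V.~Shevchishin, \emph{Gromov compactness theorem for stable curves}, arXiv:math/9903047, 1999.

\bibitem{Ko} U.~Koschorke, \emph{Vector fields and other vector bundle morphisms: a singularity approach}, Lecture Notes in Mathematics, vol.~847, Springer, 1981.

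\bibitem{LMP} N.~Levenberg, G.~Martin, and E.~A. Poletsky, \emph{Analytic disks and pluripolar sets}, Indiana Univ. Math. J. \textbf{41} (1992), 515--532.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second ed., American Mathematical Society Colloquium Publications, vol.~52, 2012.

\bibitem{PP} P.~Pankka and J.~Pim, \emph{Nodal resolution of quasiregular curves via bubble trees}, arXiv:2510.02927, 2025.

\bibitem{Sch} W.~Schmaltz, \emph{Pseudocycle Gromov-Witten invariants are a strict subset of polyfold Gromov-Witten invariants}, arXiv:2308.14204, 2023.

\bibitem{We} J.-Y. Welschinger, \emph{Invariants entiers en g\'eom\'etrie \'enum\'erative r\'eelle}, arXiv:1003.2707, 2010.

\bibitem{Wen} C.~Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. (2) \textbf{198} (2023), 93--230.

\end{thebibliography}
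\end{document}
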